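\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\title[The number of Steiner triple systems]{The asymptotic number of Steiner triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\STS}{STS}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We count Steiner triple systems of large order. Our main result is that for
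$n\equiv1,3\pmod 6$ the number of such systems on $n$ labelled points is
$$(1+o(1))\,\sqrt3\;2^{(n-1)/2}\,e^{n/12+19/72}\,(n/e^2)^{n(n-1)/6}.$$
Earlier results gave only the leading terms of the logarithm of this number.
We write the count as a coefficient of a polynomial in a symmetric matrix, and
we use the decomposition of such polynomials according to Young diagrams to
restrict attention to matrices close to rank one. There the coefficient is
given by a convergent series of cumulants, which we evaluate by a form of the
genus expansion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counting Steiner triple systems}

A Steiner triple system of order $n$ is a partition of the edges of the
complete graph on $\{1,\dots,n\}$ into triangles. Kirkman \cite{Kirkman} showed
that one exists exactly when $n\equiv1,3\pmod6$. We denote their number by
$\STS(n)$. Computer enumeration reaches order $21$ \cite{KO,HO}, and for larger
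orders one has to rely on asymptotics. Wilson \cite{Wilson} conjectured that
\begin{equation}
\label{eq:wilson}
\STS(n)=\big((1+o(1))\,n/e^2\big)^{n^2/6}.
\end{equation}
The upper bound was proved by Linial and Luria \cite{LL} by the entropy method.
The lower bound was proved by Keevash \cite{Keevash}, who completed the outcome
of a random greedy process with the help of his existence theory for designs.

The error in \eqref{eq:wilson} is raised to the power $n^2/6$. Even the
quantitative versions of these arguments \cite{Kwan} determine $\STS(n)$ only
up to a factor $\exp(n^{2-c})$ with a small $c>0$. In this article we determine
it up to a factor $1+o(1)$. To our knowledge no formula of this precision was
known.

\subsection{Sharp formulas for related objects}

Kuperberg, Lovett and Peled \cite{KLP} found sharp asymptotics for designs in
which every pair is covered many times. They use a local central limit theorem,
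which does not apply when every pair is covered once. Among the problems with
constraints of the latter kind, sharp formulas are known for Latin rectangles
with $o(n)$ rows, by the work of Godsil and McKay \cite{GM} and Li \cite{Li},
and for transversals of quasirandom Latin squares, by the work of Eberhard,
Manners and Mrazovi\'c \cite{EMM}. The last of these papers is the closest to
ours. Like its authors, we expand a part of low degree into a series and bound
the rest by norm estimates, in the manner of the circle method.

\subsection{Disjoint product, cumulants and genus expansion}

Our calculation of cumulants resembles the method by which \'Sniady \cite{Sniady} proved
Gaussian fluctuations of Young diagrams. He compared the ordinary product of
partial permutations with their disjoint product, which vanishes when the
supports overlap. The two products are related by cumulants, and these are sums
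over connected gluings of the factors. An Euler-type count shows that each
gluing lowers the order of magnitude, so that only a few cumulants matter.

A Steiner triple system is a term in a disjoint power of the sum of all
triangles. We realize this disjoint product as the mean value of an ordinary
product of independent random variables and, like \'Sniady, we handle cumulants
of products by the Leonov--Shiryaev formula. The role
of the genus is played by the defect of a family of glued triangles (Section
\ref{subsec:defect}). Two triangles glued into a sphere contribute a term of
order $n$ to $\log\STS(n)$, a short list of gluings contributes constants, and
all other gluings are negligible.

A central limit theorem needs only cumulants of fixed order, whereas we need
orders up to almost $n^2$. We handle them by the criterion of Koteck\'y and
Preiss \cite{KP}. We then use the absence of zeros to truncate the series, as
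in the interpolation method of Barvinok \cite{Barvinok}.

\subsection{Young diagrams with one long row}

The expansion cannot be applied directly. Triangles interact strongly through
the degrees of the vertices, and the parity conditions produce exponentially
many saddle points of equal weight. All these saddle points are matrices of
rank one. We isolate them by decomposing polynomials in a symmetric matrix into
irreducible components, indexed by Young diagrams. The diagram with one row can
be treated exactly, and we expand around it.

\subsection{Overview of this article}

Section \ref{sec:prelim} collects the notation and the known results which we
use. The main result, Theorem \ref{theo:main}, is stated in Section
\ref{sec:main} and compared with the known values. Section \ref{sec:proof}
contains its proof, except for the calculation of finitely many cumulants,
which is carried out in Section \ref{sec:cumulants}.

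\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

Throughout, $n\equiv1,3\pmod6$ is large and
$$N=\binom n2,\qquad k=\lfloor n^{2-1/100}\rfloor.$$
The letters $C,c$ denote positive constants which may change from line to line.
An edge is a two-element subset $e=ij$ of $\{1,\dots,n\}$. Our matrices are
complex, symmetric and of size $n\times n$, unless we say otherwise. We write
$\|X\|$ for the operator norm and $\|X\|_p$ for the $\ell^p$ norm of the
singular values. The transpose involves no conjugation, and $\one$ is the
vector of ones. For a real unit vector $\xi$ we put
$$P_\xi X=X-(\xi^TX\xi)\,\xi\xi^T.$$
This is an orthogonal projection for $\|\cdot\|_2$, and
$\|P_\xi X\|_3\le2\|X\|_3$.

For a polynomial $f(X)$ let $\Lambda f$ be the coefficient of the monomial
$\Psi=\prod_{i<j}X_{ij}$. If $\Phi(X)=(\Tr X^3)^{N/3}$, then
\begin{equation}
\label{eq:sts}
\Lambda\Phi=6^{N/3}\,(N/3)!\;\STS(n).
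\end{equation}

\subsection{The disjoint product as a mean value}

Let $\vartheta\in[-\pi,\pi]$ have the density $(1+\cos\vartheta)/2\pi$, familiar
from Riesz products, and let $u_e$ be independent copies of $2e^{i\vartheta}-1$.
We denote by $u$ the matrix with these entries and with zero diagonal. The mean
of $(1+u_e)^m$ is $1$ for $m\le1$ and $0$ for $m\ge2$. Thus the mean of a
product of variables $1+u_e$ detects whether the edges are distinct. It follows
that for a polynomial $g$ in one variable and $h>0$
\begin{equation}
\label{eq:disjoint}
hg(0)+g'(0)=h\,\E\, g\Big(\frac{1+u_e}h\Big),\qquad
\E u_e^m=(-1)^{m-1}(m-1).
\end{equation}

\subsection{Classical cumulants}

The cumulant $\kappa(X_1,\dots,X_r)$ is the coefficient of $z_1\cdots z_r$ in
$\log\E\exp\sum z_iX_i$. It is multilinear, and it vanishes if the arguments
split into two independent groups. The formula of Leonov and Shiryaev \cite{LS}
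concerns arguments which are themselves products. It expresses their cumulant
as a sum over those partitions of the set of all factors which connect the
arguments with each other. Each partition contributes the product of the
cumulants of its blocks.

\subsection{Polynomials in a symmetric matrix}
\label{subsec:FK}

The following facts can be found in \cite[Chapter XI]{FK}. We equip polynomials
with the scalar product of the Gaussian probability measure proportional to
$e^{-\Tr XX^*}$. Monomials are orthogonal and $\Lambda f=2^N\langle
f,\Psi\rangle$. The unitary group acts by $X\mapsto UXU^T$. The homogeneous
polynomials of degree $N$ form an orthogonal sum of pairwise inequivalent
irreducible modules $\mathcal P_\lambda$, where $\lambda$ runs over the Young
diagrams with $N$ boxes and at most $n$ rows. The dimension $d_\lambda$ of
$\mathcal P_\lambda$ is that of the $GL_n$-module with highest weight
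$2\lambda$. The module $\mathcal P_\lambda$ contains
$\Delta_\lambda=\prod_i\Delta_i^{\lambda_i-\lambda_{i+1}}$, where $\Delta_i$
are the leading principal minors. Finally, for $f\in\mathcal P_\lambda$ and the
Haar probability measure $dU$,
\begin{equation}
\label{eq:FK}
\|f\|^2=\prod_i\prod_{j=1}^{\lambda_i}\Big(\frac{n-i}2+j\Big)
\int|f(UU^T)|^2\,dU.
\end{equation}

\subsection{Concentration}

\begin{lemma}
\label{lem:conc}
Let $y$ have zero diagonal and independent, centered, uniformly bounded entries
$y_e$.
\begin{enumerate}
\item We have $\PP(\|y\|_3>Cn^{5/6}+t)\le Ce^{-ct^2}$ for $t\geq 0$.
\item If each $y_e$ is a scalar multiple of $u_e$, then $y=y_1+y_2$, where
$\|y_1\|\le C\sqrt n$, $|\Tr y_1^3|\le Cn^2$ and $\E\exp(c\|y_2\|_2^2)\le2$.
\end{enumerate}
\end{lemma}
\begin{proof}
It is standard that $\E\|y\|\le C\sqrt n$. The first part is Talagrand's
inequality for the convex Lipschitz function $\|y\|_3$ \cite[Chapter
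4]{Ledoux}. Since $\E|\Tr y^3|^2\le Cn^3$, the outcomes which satisfy the two
conditions required of $y_1$ have probability at least $1/2$. We take for $y_1$
the nearest such outcome. The second derivative of $\log(1+\cos\vartheta)$ is at
most $-1/2$, so the last estimate is Gaussian concentration for uniformly
log-concave measures \cite[Chapter 2]{Ledoux}.
\end{proof}

\subsection{The Koteck\'y--Preiss criterion}
\label{subsec:KP}

Let $w(\gamma)$ be complex weights of the nonempty sets $\gamma$ of edges. Let
$\Xi$ be the sum of $\prod w(\gamma)$ over all families of pairwise disjoint
sets. If $\sum_{\gamma\ni e}|w(\gamma)|\exp|\gamma|\le1$ for every edge $e$,
then $\Xi\ne0$, and the branch of the logarithm which vanishes for zero weights
satisfies $|\log\Xi|\le\sum_\gamma|w(\gamma)|\exp|\gamma|$ \cite{KP}.

\section{The number of Steiner triple systems}
\label{sec:main}

\subsection{The asymptotic formula}

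We now state the main result. Its proof occupies Sections \ref{sec:proof} and
\ref{sec:cumulants}.

\begin{theorem}
\label{theo:main}
As $n\to\infty$ with $n\equiv1,3\pmod6$,
\begin{equation}
\label{eq:main}
\STS(n)=(1+o(1))\,\sqrt3\;2^{(n-1)/2}\,e^{n/12+19/72}
\Big(\frac n{e^2}\Big)^{n(n-1)/6}.
\end{equation}
Equivalently,
\begin{equation}
\label{eq:main2}
\STS(n)=\frac{2^NN!\,\big((n-2)!!\big)^n}{(2N-1)!!\;6^{N/3}(N/3)!}\,
\exp\Big(\frac{5n}{12}+\frac{13}{72}+o(1)\Big).
\end{equation}
\end{theorem}

The two forms agree by Stirling's formula, which gives
$$\frac{2^NN!}{(2N-1)!!}\sim\sqrt{\pi N},\qquad
\big((n-2)!!\big)^n\sim2^{n/2}e^{-1/12}\Big(\frac{n-1}e\Big)^N,$$
and by $(1-1/n)^{2N/3}\sim e^{-n/3+1/6}$.

\begin{remark}
The proof uses no construction of designs and no absorption. In particular it
does not assume that $\STS(n)>0$.
\end{remark}

\subsection{Examples}

The following values play no part in the proof, but they test the constant.

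\begin{example}[Order $19$]
Kaski and \"Osterg\aa rd \cite{KO} found $\STS(19)\approx1.34841\cdot10^{27}$.
The logarithm of this number is $62.469$, and \eqref{eq:main} without the error
term gives $62.468$.
\end{example}

\begin{example}[Order $21$]
Heinlein and \"Osterg\aa rd \cite{HO} found about $1.47962\cdot10^{16}$
isomorphism classes. If we neglect automorphisms and multiply by $21!$, the
logarithm is $82.613$, and \eqref{eq:main} gives $82.611$.
\end{example}

\section{Proof of the main result}
\label{sec:proof}

\subsection{Toy example}
\label{subsec:toy}

Let $\xi$ be a uniformly random real unit vector, let
$c_N=\E\xi_1^{2N}=e^{-O(n\log n)}$, and consider the zonal polynomial of the
diagram with one row,
\begin{equation}
\label{eq:Z}
Z(X)=c_N^{-1}\,\E(\xi^TX\xi)^N=\frac{[z^N]\det(1-zX)^{-1/2}}{[z^N](1-z)^{-1/2}}.
\end{equation}
It agrees with $\Phi$ on matrices of rank one, and its coefficient is easy to
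find. Put $\sigma=\sqrt n\,\xi$ and $\varpi(\sigma)=\prod_i\sigma_i^{n-1}$.
Replacing $\xi$ by a Gaussian vector gives the second equality in
\eqref{eq:Z}, as well as
\begin{gather}
\label{eq:LZ}
\Lambda Z=c_N^{-1}N!\,(2/n)^N\,\E\varpi=\frac{2^NN!\,((n-2)!!)^n}{(2N-1)!!}
=(n/e)^Ne^{O(n)},\\
\label{eq:varpi}
\E\varpi=\frac{n^N((n-2)!!)^n}{n(n+2)\cdots(n+2N-2)}=n^{-n/2}e^{O(n)}.
\end{gather}
By \eqref{eq:sts}, formula \eqref{eq:main2} says that
\begin{equation}
\label{eq:goal}
\Lambda\Phi/\Lambda Z=\exp\big(5n/12+13/72+o(1)\big).
\end{equation}

We will insert the quotient $Q=\Phi/Z$ under the mean in \eqref{eq:Z}. This
raises three difficulties:
\begin{enumerate}
\item $Q$ is not a polynomial, so it has to be truncated (Sections
\ref{subsec:local}--\ref{subsec:trunc});
\item the vectors $\sigma$ whose coordinates are far from $\pm1$ need a
separate estimate (Section \ref{subsec:atypical});
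\item for the other vectors we obtain an oscillating mean value, which has to
be calculated by cumulants (Sections \ref{subsec:typical} and
\ref{sec:cumulants}).
\end{enumerate}

\subsection{Localization}
\label{subsec:local}

Let $\omega=2n^{-1/30}$ and
$$\DD=\{Y+Y':\ \|Y\|_2\le1,\ \|Y'\|_3\le\omega\}.$$

\begin{proposition}
\label{prop:local}
Every homogeneous polynomial $f$ of degree $N$ satisfies
$$|\Lambda f|\le\exp(Cn^{2-1/60})\;\Lambda Z\;\sup_{\DD}|f|.$$
\end{proposition}
\begin{proof}
Let $f_\lambda$ be the component of $f$ in $\mathcal P_\lambda$ and let
$S=\diag(s_i)$ with $s_i\ge0$. Evaluation at $S$ is a functional on $\mathcal
P_\lambda$ of norm at least $\Delta_\lambda(S)/\|\Delta_\lambda\|$. Schur's
orthogonality relations therefore give
\begin{equation}
\label{eq:schur}
\|f_\lambda\|\prod_is_i^{\lambda_i}\le
\sqrt{d_\lambda}\;\|\Delta_\lambda\|\,\max_U|f(USU^T)|.
\end{equation}
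Put $\beta_i=\binom{n+\lambda_i}n$. The module with highest weight $2\lambda$
embeds in $\bigotimes_i(\mathrm{Sym}^{\lambda_i}\mathbb C^n)^{\otimes2}$, so
$d_\lambda\le\prod\beta_i^2$. Minors of a unitary matrix have modulus at most
one, so \eqref{eq:FK} gives $\|\Delta_\lambda\|^2\le\prod\lambda_i!\,\beta_i$.

We apply \eqref{eq:schur} first to $\Psi$, with $s_i^2=\lambda_i/N$. Then
$\|USU^T\|_2=1$, and $|\Psi(USU^T)|\le(2N)^{-N/2}$ by the inequality of
arithmetic and geometric means.

Call a row short if $\lambda_i\le n^{3/2}$. We apply \eqref{eq:schur} to $f$
with $s_i^2=n^{1/10}\lambda_i/N$ for the short rows and $s_i^2=\lambda_i/N$ for
the others. The sum of $s_i^3$ over the short rows is at most
$n^{3/20}(n^{3/2}/N)^{1/2}\le\omega^3$, so $USU^T\in\DD$. With $p=n^{-1/60}$,
the two estimates and Stirling's formula give
$$|\Lambda f_\lambda|\le2^N\|\Psi_\lambda\|\,\|f_\lambda\|\le
(n/e)^Ne^{O(n\log n)}\prod_{\text{long}}\beta_i^3
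\prod_{\text{short}}(\beta_ip^{\lambda_i})^3\;\sup_\DD|f|.$$
There are at most $\sqrt n$ long rows, so the first product is
$e^{O(n^{3/2}\log n)}$. Since $\beta_ip^{\lambda_i}\le(1-p)^{-n-1}$, the second
product is at most $e^{O(pn^2)}$. We sum over the $e^{O(n)}$ diagrams and use
\eqref{eq:LZ}.
\end{proof}

\subsection{The quotient near matrices of rank one}
\label{subsec:quotient}

For a real unit vector $v$ we put $\Pi=1-vv^T$ and
\begin{equation}
\label{eq:coord}
\begin{gathered}
a=v^TXv,\qquad b=\Pi Xv,\qquad X'=\Pi X\Pi,\\
t_j=a^{-j}\Tr X'^j\quad(j\ge1),\qquad B_j=a^{-j-2}\,b^TX'^jb\quad(j\ge0).
\end{gathered}
\end{equation}
We give weight $j$ to $t_j$ and weight $j+2$ to $B_j$. A power series will be
called tame if for every $d$ the moduli of its coefficients of weight $d$ sum
to at most $C^{d+1}$, uniformly in $n$.

\begin{lemma}
\label{lem:quotient}
There is $\delta>0$ with the following property. If $|t_3|\le\delta^3$ and
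$|t_j|\le n\delta^j$, $|B_j|\le\delta^{j+2}$ for all $j$, then $Z(X)\ne0$ and
\begin{equation}
\label{eq:logQ}
\log Q(X)=\frac N3H-\frac12\sum_{j\ge1}\frac{t_j}{j\theta^j}+G_1+\frac1nG_2.
\end{equation}
Here $\theta-1$ and $G_1$ are tame series in $(B_j)$ without constant term,
$G_2$ is a tame series in $(t_j/n)$ and $(B_j)$, and $H$ is a tame series in
$t_3$ and $(B_j)$. Moreover
\begin{equation}
\label{eq:H}
H=t_3-3B_2-3t_3B_0-\tfrac12t_3^2+\cdots,
\end{equation}
where the omitted monomials have weight at least $5$ even if $t_3$ is given
weight $2$.
\end{lemma}
\begin{proof}
By homogeneity we may assume that $a=1$. The block form of $X$ gives
\begin{gather*}
\Tr X^3=1+3B_0+3B_1+t_3,\\
\det(1-zX)=g(z)\exp\Big(-\sum_j\frac{t_jz^j}j\Big),\qquad
g(z)=1-z-\sum_jB_jz^{j+2}.
\end{gather*}
We treat $t_j,B_j$ as independent complex variables. For small $\delta$,
Rouch\'e's theorem shows that $g(z)=(1-\theta z)g_1(z)$, where $\theta-1$ and
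$g_1-1$ are $O(\delta^2)$ on $|z|\le3$. The function
$G(z)=g_1(z)^{-1/2}\exp(\sum t_jz^j/2j)$ satisfies $|\log G|\le Cn$ on this
disc. Wrapping the contour of integration around the cut, we get
\begin{multline*}
\theta^{-N}[z^N](1-\theta z)^{-1/2}G(z)\\
=\frac1\pi\int_1^2z^{-N-1}(z-1)^{-1/2}G(z/\theta)\,dz+O(2^{-N}e^{Cn}).
\end{multline*}
We have $|G(z/\theta)/G(1/\theta)-1|\le e^{Cn(z-1)}-1$ and $n/N=O(1/n)$. Hence
\eqref{eq:Z} gives $Z=\theta^NG(1/\theta)(1+O(1/n))$. This is \eqref{eq:logQ}
with $H=\log(\Tr X^3/\theta^3)$ and $G_1=\frac12\log g_1(1/\theta)$.

The functions $\theta,H,G_1,G_2$ are bounded and holomorphic, and there are at
most $C^d$ monomials of weight $d$. By Cauchy's estimates their series are
tame, and we decrease $\delta$ so that they converge absolutely. Finally,
$\theta(\theta-1)=\sum B_j\theta^{-j}$. Therefore
$\theta^3=1+3\theta(\theta-1)+(\theta-1)^3$ equals $1+3B_0+3B_1+3B_2$ up to
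terms of weight at least $5$, which proves \eqref{eq:H}.
\end{proof}

In particular, if $\|A\|_3\le c|\rho|$ with a small constant $c$, then
\begin{equation}
\label{eq:Qbound}
|\log Q(\rho vv^T+A)|\le CN\,\frac{|\Tr A^3|+\|A\|^3}{|\rho|^3}+Cn.
\end{equation}
Let $Q(\xi\xi^T+A)=\sum_jq_{j,\xi}(A)$ be the expansion into homogeneous
polynomials. Cauchy's estimate on the ball $\|A\|_3\le n^{-1/3}$ gives
\begin{equation}
\label{eq:crude}
|q_{j,\xi}(A)|\le e^{Cn}\big(n^{1/3}\|A\|_3\big)^j.
\end{equation}

\subsection{Truncation}
\label{subsec:trunc}

We approximate $\Phi$ by the homogeneous polynomial
$$\tilde\Phi(X)=c_N^{-1}\,\E\sum_{j\le k}(\xi^TX\xi)^{N-j}q_{j,\xi}(P_\xi X).$$

\begin{proposition}
\label{prop:trunc}
We have $\sup_\DD|\Phi-\tilde\Phi|\le e^{-k/2}$. Consequently
$\Lambda\Phi-\Lambda\tilde\Phi=o(\Lambda Z)$.
\end{proposition}
\begin{proof}
Let $X=Y+Y'\in\DD$, $a=\xi^TX\xi$ and $\alpha=1-|\xi^TY\xi|$. Then $|a|$ is
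within $\omega$ of $1-\alpha$, and $\|P_\xi X\|_3\le\sqrt{2\alpha}+2\omega$. Fix
a small constant $\alpha_0$. We call $\xi$ near if $\alpha\le\alpha_0$ and far
otherwise. By \eqref{eq:crude}, for a far $\xi$ the sum in the definition of
$\tilde\Phi$ is at most $e^{-N\alpha_0+o(N)}$.

For a near $\xi$ and $|z|\le2$, inequality \eqref{eq:Qbound} gives
$$\log|Q(a\xi\xi^T+zP_\xi X)|\le CN(\alpha^{3/2}+\omega)\le N\alpha/2+CN\omega.$$
Since $|a|^N\le e^{-N\alpha+N\omega}$, Cauchy's estimate shows that the sum
differs from $a^NQ(X)$ by at most $2^{-k}e^{CN\omega}$.

Suppose that some vector is near. Then $\Phi(X)=c_N^{-1}\E[a^N]\,Q(X)$ and
$|Q(X)|\le e^{N\alpha_0/2+o(N)}$, so the far vectors contribute at most
$e^{-cN}$ to $\Phi(X)$. The claim follows because $N\omega$ and $\log c_N$ are
$o(k)$.

Suppose now that all vectors are far, so that $|\tilde\Phi(X)|\le e^{-cN}$.
Multiply $Y$ by a phase so that an eigenvalue $\mu$ of the largest modulus
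becomes nonnegative. The Hermitian part of $Y$ is the real symmetric matrix
$\operatorname{Re}Y$, and it has an eigenvalue which is at least $\mu$. Hence
$\mu\le1-\alpha_0$. It follows that $|\Tr Y^3|\le\mu\|Y\|_2^2\le1-\alpha_0$ and
$|\Phi(X)|\le e^{-cN}$.

The last assertion follows from Proposition \ref{prop:local}.
\end{proof}

Let $\rho$ be independent of $\xi$ and such that $n\rho/2$ has the density
$s^Ne^{-s}/N!$. For a matrix $x$ with zero diagonal we put
$$Q_k(x)=\sum_{j\le k}q_{j,\xi}(P_\xi x/\rho),\qquad
I(\sigma,\rho)=\prod_{i<j}\Big(\sigma_i\sigma_j+
\frac{\partial}{\partial x_{ij}}\Big)Q_k\,\Big|_{x=0}.$$
If $q$ is homogeneous of degree $m$, then
$$\Lambda\big((\xi^TX\xi)^{N-m}q\big)=(2/n)^{N-m}(N-m)!\,
\prod_{i<j}\Big(\sigma_i\sigma_j+\frac{\partial}{\partial x_{ij}}\Big)q\,
\Big|_{x=0},$$
and $(2/n)^{N-m}(N-m)!=(2/n)^NN!\,\E\rho^{-m}$. Together with \eqref{eq:LZ} and
Proposition \ref{prop:trunc} this gives
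\begin{equation}
\label{eq:integral}
\frac{\Lambda\Phi}{\Lambda Z}=\frac{\E I(\sigma,\rho)}{\E\varpi(\sigma)}+o(1).
\end{equation}
The function $Q$ is invariant under orthogonal conjugation and $n-1$ is even.
Hence $I$ and $\varpi$ do not change when a coordinate of $\sigma$ changes
sign. From now on $\sigma$ is conditioned to have positive coordinates.

\subsection{Atypical vectors}
\label{subsec:atypical}

Let $\nu$ be the Euclidean norm of $\sigma-\one$ and let
$$\RR=\big\{(\sigma,\rho):\ \nu\le R,\ \ \min_i\sigma_i\ge\varepsilon,\ \
|\rho-n|\le R\sqrt n\big\}.$$

\begin{proposition}
\label{prop:atypical}
There are constants $R\ge1$ and $0<\varepsilon\le1/6$ such that the complement
of $\RR$ contributes $O(1)$ to the right-hand side of \eqref{eq:integral}.
\end{proposition}
\begin{proof}
In this proof $C$ does not depend on $\varepsilon$ or $R$. Let
$\BB=\{i:\sigma_i<1/6\}$, so that $|\BB|\le2\nu^2$. In the definition of $I$ we
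use \eqref{eq:disjoint} for the edges disjoint from $\BB$. For the other edges
we use Cauchy's estimate on the circle $|x_e|=\varepsilon^{-2}$. Let
$\tilde\sigma_i=\sigma_i+\varepsilon$ for $i\in\BB$ and
$\tilde\sigma_i=\sigma_i$ otherwise. If $ij$ meets $\BB$, then
$\sigma_i\sigma_j+\varepsilon^2\le\tilde\sigma_i\tilde\sigma_j$. Therefore
$$|I|\le\varpi(\tilde\sigma)\,\max_{x'}\E_u|Q_k(x)|,\qquad
x=\eta\eta^T-D+y+x'.$$
Here $\eta_i=1/\sigma_i$ outside $\BB$ and $\eta_i=0$ on $\BB$,
$D=\diag(\eta_i^2)$, $y_{ij}=\eta_i\eta_ju_{ij}$, and $x'$ has entries of
modulus $\varepsilon^{-2}$ on the edges which meet $\BB$ and zeros elsewhere.

We have $\tilde\sigma_i\le e^{\sigma_i-1}$ and $\sum(\sigma_i-1)=-\nu^2/2$.
Thus $\varpi(\tilde\sigma)\le e^{-(n-1)\nu^2/2}$, with an additional factor
$(6\varepsilon)^{n-1}$ if $\min\sigma_i<\varepsilon$.

Split $y=y_1+y_2$ as in Lemma \ref{lem:conc}, and put $t=\|y_2\|_2$ and
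$s=t+\varepsilon^{-2}\sqrt n(1+\nu)$. Then $A=P_\xi x$ equals $y_1+(y_2-D)+E$,
where
$$E=P_\xi(\eta\eta^T-\sigma\sigma^T+x')-\big(\xi^T(y-D)\xi\big)\xi\xi^T.$$
Since $|\eta_i-\sigma_i|\le7|\sigma_i-1|$, we have $\|E\|_2\le Cs$. The rank of
$E$ is at most $2|\BB|+2$, so $\|E\|_1\le Cs^2/\sqrt n$. Also
$\|y_2-D\|_2\le t+C\sqrt n$. H\"older's inequality now gives
$$|\Tr A^3|+\|A\|^3\le C(n^2+n^{3/2}t+s^3),\qquad\|A\|_3\le C(n^{5/6}+s).$$
It follows that for $\rho\ge n/2$
$$\log|Q_k(x)|\le C\big(n+\sqrt n\,t+s^2/\log n\big).$$
Indeed, for $s\le n/\log n$ we use \eqref{eq:Qbound} and
$|Q_k(x)|\le2\max_{|z|=2}|Q(\rho\xi\xi^T+zA)|$. For larger $s$ the bound
$O(k\log n)$ given by \eqref{eq:crude} is enough.

We average over $u$ and obtain $|I|\le\exp(Cn-n\nu^2/3)$ for $\rho\geq n/2$ and
large $n$, again with an additional factor $(6\varepsilon)^{n-1}$ if
$\min\sigma_i<\varepsilon$. The usual bound for spherical caps gives
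$\PP(\nu\le r)\le2^n(r/\sqrt n)^{n-1}$, whence $\E e^{-n\nu^2/6}\le
C^nn^{-n/2}$. Moreover $\PP(|\rho-n|>R\sqrt n)\le e^{-cR^2n}$. By
\eqref{eq:varpi}, the part of the complement of $\RR$ with $\rho\ge n/2$
contributes at most $e^{Cn}\big(e^{-cR^2n}+(6\varepsilon)^{n-1}\big)$. This is
bounded for large $R$ and small $\varepsilon$.

For $\rho<n/2$ we have $|I|\le e^{O(k\log n)}(n/\rho)^k$ by \eqref{eq:crude}.
The event has probability at most $e^{-cN}$, so its contribution is $o(1)$ by
the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Typical vectors: convergence of the cumulant expansion}
\label{subsec:typical}

We fix $R$ and $\varepsilon$, and constants may now depend on them. Let
$(\sigma,\rho)\in\RR$. We put $\eta_i=1/\sigma_i$ for all $i$, and
$$D=\diag(\eta_i^2),\qquad y_{ij}=\eta_i\eta_ju_{ij},\qquad x=\eta\eta^T-D+y.$$
Then $I=\varpi(\sigma)\,\E_uQ_k(x)$ by \eqref{eq:disjoint}. Since
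$\xi^Tx\xi=n-1+\xi^Ty\xi$,
\begin{equation}
\label{eq:X}
\begin{gathered}
X:=\rho\xi\xi^T+P_\xi x=\eta\eta^T+A,\qquad A=y-D+\tau\xi\xi^T,\\
\tau=\tau_0-\xi^Ty\xi,\qquad\tau_0=\rho-n+1.
\end{gathered}
\end{equation}
We use the coordinates \eqref{eq:coord} with $v=\eta/|\eta|$; note that
$|\eta|^2\ge n$. We regard $\F(u)=\log Q(X)$ as a power series in the entries
of $u$, and we define numbers $\ell_d$ by the formal identity
\begin{equation}
\label{eq:ell}
\sum_{d\ge0}\ell_dz^d=\log\E e^{\F(zu)}=\sum_{r\ge1}\frac1{r!}\,
\kappa\big(\underbrace{\F(zu),\dots,\F(zu)}_{r\text{ times}}\big).
\end{equation}
Let $\ell=\ell_0+\dots+\ell_{1400}$.

\begin{proposition}
\label{prop:cluster}
Uniformly on $\RR$ we have $I/\varpi=\exp(\ell+o(1))+O(1)$.
\end{proposition}
\begin{proof}
\emph{Step 1: change of the truncation.} Let $[e^\F]_{\le k}$ be the Taylor
polynomial of $e^\F$ of degree $k$, and let $r=n^{-1/250}$. Suppose that
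$\|u\|_3\le rn$. Then $\|P_\xi x\|_3$ and $\|A\|_3$ are at most $Crn$, and
$Nr^3=o(k)$. By \eqref{eq:Qbound} and Cauchy's estimate, both $Q_k(x)$ and
$[e^\F]_{\le k}(u)$ are within $2^{-k}e^{o(k)}$ of $Q(X)$. The complementary
event has probability at most $e^{-cr^2n^2}$ by Lemma \ref{lem:conc}. On it both
polynomials are at most $e^{O(k\log n)}$, by \eqref{eq:crude} and its analogue
for $e^\F$. Since $k\log n=o(r^2n^2)$, we get
$I/\varpi=\E[e^\F]_{\le k}+o(1)$.

\emph{Step 2: a majorant.} The entries of $\xi$ and $v$ are $O(n^{-1/2})$. With
$J=\one\one^T/n$, the matrices $\Pi$ and $A$ are therefore dominated, entry by
entry and coefficient by coefficient, by
$$1+CJ\qquad\text{and}\qquad\hat A=C\big(u+1+(\sqrt n+\Tr uJ)J\big).$$
The series $1/a$ is dominated by $(n-C\Tr\hat AJ)^{-1}$, and $b=\Pi Av$,
$X'=\Pi A\Pi$. We substitute these majorants into \eqref{eq:logQ} with all
coefficients replaced by their moduli, and we drop the constant term. This
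gives a majorant $\hat\F$ of $\F-\F(0)$ which is invariant under permutations
of the vertices. Every monomial of $H$ has weight at least $3$, so
\begin{equation}
\label{eq:major}
|\hat\F(u)|\le C(Nr^3+n)\qquad\text{if }\|u\|_3\le rn,\quad n^{-1/2}\le r\le c,
\end{equation}
for arbitrary complex entries $u_e$.

By a family we mean a sequence of $l\geq 1$ nonconstant monomials in $u$. Its
mass is the product of their coefficients in $\hat\F$, divided by $l!$, and its
degree is the degree of their product. It is admissible if no variable has
exponent exactly one in this product. It is connected if it cannot be split
into two parts without a common variable. Let $\Omega_d$ be the total mass of
the admissible families of degree $d$, and let $W_d$ be the total mass of the
connected ones.

\emph{Step 3: all families.} Let $\hat u_e$ be independent, equal to $2$ with
probability $1/3$ and to $-1$ otherwise. Their mean is zero and all other
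moments are at least one. Hence $\Omega_d\le\E\,[z^d]e^{\hat\F(z\hat u)}$. Let
$k\le d\le2k$ and choose $r$ with $Nr^3=k$. Lemma \ref{lem:conc} gives
$\E\|\hat u\|_3^d\le(C\sqrt k)^d$. By \eqref{eq:major} and Cauchy's estimate,
\begin{equation}
\label{eq:Omega}
\Omega_d\le e^{Ck}\big(C\sqrt k/(rn)\big)^d\le(Cn^{-1/600})^d.
\end{equation}

\emph{Step 4: connected families.} Let $1\le d\le k$ and $m=\lceil k/d\rceil$.
Then $W_d^m/m!$ is the total mass of the families equipped with a partition
into $m$ connected admissible blocks of degree $d$. Choose $m$ blocks
independently, with probabilities proportional to their masses. By symmetry
each block uses a given edge with probability at most $d/N$. Thus the
probability that some edge is used by more than $300$ blocks is at most
$N(2k/N)^{301}<1/2$.

On the other hand, a given family has at most $300^{md}$ partitions into
connected blocks in which every edge is used by at most $300$ blocks. Indeed,
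number the blocks at each edge, and label every occurrence of the edge by the
number of its block. Since the blocks are connected, the labels determine them.
Therefore $W_d^m/m!\le2\cdot300^{md}\,\Omega_{md}$, and \eqref{eq:Omega} gives
\begin{equation}
\label{eq:W}
d\,W_d\le4k\,(Cn^{-1/600})^d.
\end{equation}

\emph{Step 5: absence of zeros.} We expand $\E e^{\F(zu)-\F(0)}$ into families.
Only the admissible ones contribute, and the mean factorizes over connected
components. Let $w(\gamma)$ be the contribution of the connected families of
degree at most $k$ which use exactly the set of edges $\gamma$. Then the
polynomial $\Xi(z)$ from Section \ref{subsec:KP} agrees with $\E
e^{\F(zu)-\F(0)}$ up to degree $k$. We have $|\E u_e^m|\le2^m$. By symmetry of
$\hat\F$ and by \eqref{eq:W}, for $|z|\le n^{1/700}$ and every edge $e$
$$\sum_{\gamma\ni e}|w(\gamma)|\exp|\gamma|\le
\sum_{d\le k}\frac dN\,W_d\,(6|z|)^d=o(k/N).$$
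So on this disc $\Xi$ has no zeros and $|\log\Xi|=o(k)$. By Cauchy's estimate,
the Taylor coefficients of $\Xi$ beyond degree $k$ sum to $O(e^{-k})$, and those
of $\log\Xi$ beyond degree $1400$ sum to $o(1)$. Finally, $|\F(0)|\le Cn$ by
\eqref{eq:Qbound}, and the claim follows from Step 1.
\end{proof}

It remains to know the value of $\ell$. The proof of the next theorem is
deferred to Section \ref{sec:cumulants}.

\begin{theorem}
\label{theo:cumulants}
Uniformly on $\RR$ we have $\ell=5n/12+O(1+|\tau_0|)$. If in addition
\begin{equation}
\label{eq:typ}
\max_i|\sigma_i-1|\to0,\qquad\sum_i(\sigma_i^2-1)^2\to2,\qquad\tau_0=O(1),
\end{equation}
then $\ell=5n/12-59/72-\tau_0+o(1)$.
\end{theorem}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We reweight the law of $\sigma$ by the density $\varpi/\E\varpi$. Under the new
law $\sigma_i^2=n\chi_i/\sum_j\chi_j$, where $\chi_i$ are independent
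chi-square variables with $n$ degrees of freedom. Hence the first two
conditions of \eqref{eq:typ} hold in probability. In particular $\nu^2\to1/2$,
and the probability of $\RR$ tends to one. The variable $\tau_0$ converges in
law to a centered Gaussian variable of variance $2$, and $\E e^{C|\tau_0|}$ is
bounded for every fixed $C$.

By \eqref{eq:integral}, Propositions \ref{prop:atypical} and
\ref{prop:cluster}, Theorem \ref{theo:cumulants} and uniform integrability,
$$e^{-5n/12}\,\frac{\Lambda\Phi}{\Lambda Z}\longrightarrow
e^{-59/72}\lim\E e^{-\tau_0}=e^{13/72}.$$
This is \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{theo:cumulants}}
\label{sec:cumulants}

In this section $(\sigma,\rho)\in\RR$ is fixed, all means are taken over $u$,
and all graphs and polynomials have bounded size and degree.

\subsection{Pattern statistics}

We use the orthogonal decomposition of graph statistics, as in Janson's work
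\cite{Janson}. A pattern is a simple graph $G$ without isolated vertices, in
which every edge $e$ carries a polynomial $g_e$ with $\E g_e(u_e)=0$. Let
$v(G)$, $e(G)$ and $c(G)$ be its numbers of vertices, edges and components. We
put
$$\phi(G)=\frac{e(G)+c(G)}2\ge\frac{v(G)}2.$$
A pattern statistic is a sum
$$n^{-\phi(G)}\sum_\iota\alpha(\iota)\prod_{e\in G}g_e(u_{\iota(e)})$$
over injections $\iota$ of the vertices into $\{1,\dots,n\}$, with bounded
coefficients $\alpha(\iota)$. The symbol $O_*(h)$ denotes $h$ times a
polynomial of bounded degree, with bounded coefficients, in a bounded number of
pattern statistics. The symbol $o_*(h)$ denotes $O_*(h')$ with $h'=o(h)$.

We will need the following sums, where the last one runs over the paths
with three edges, each counted once:
$$T=\frac{\Tr y^3}{6n},\quad L_1=\frac1n\sum_eu_e,\quad
L_2=\frac1n\sum_e(u_e^2+1),\quad L_3=\frac1{n^2}\sum u_eu_fu_g.$$
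The sums $L_1,L_2,L_3$ and $T/n$ are pattern statistics.

\begin{lemma}
\label{lem:walks}
Let $M=n^{-j/2}D_0uD_1\cdots uD_j$ with bounded diagonal matrices $D_i$, and
let $p,q$ be vectors with entries $O(n^{-1/2})$. Then each of $p^TMq$ and
$\frac1n\Tr M$ has bounded mean and differs from its mean by $O_*(n^{-1/2})$.
\end{lemma}
\begin{proof}
We expand into walks and group them by shape. Suppose that a shape traces a
graph with $V$ vertices and $E$ edges. We write each power of $u_e$ as its mean
plus a centered polynomial. This produces patterns $G$ which contain all the
edges traversed only once, so $j\ge2E-e(G)$. The traced graph is connected, so
$V-v(G)+c(G)-1\le E-e(G)$. After summation over the vertices outside $G$ the
coefficient is
$$O\big(n^{V-v(G)-1-j/2}\big)=O\big(n^{-\phi(G)-c(G)/2}\big).$$
The empty pattern gives the mean.
\end{proof}

\subsection{Gluings and their defect}
\label{subsec:defect}

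A gluing is a list of pieces placed in the complete graph. Each piece is either
a triangle $u_eu_fu_g$, thought of as a term of $T$, or an embedded pattern. If
there are $r$ triangles, the patterns are $G_1,\dots,G_s$, and $V$ vertices are
covered, then we define the defect as
$$r+\phi(G_1)+\dots+\phi(G_s)-V.$$
A cumulant of copies of $T$ and of pattern statistics is a sum over gluings.
The gluings of one isomorphism type contribute $O(n^{-\text{defect}})$. We call
a gluing effective if the cumulant of its pieces is not zero.

\begin{lemma}
\label{lem:defect}
An effective gluing has nonnegative defect, unless it consists of just two
copies of one triangle.
\end{lemma}
\begin{proof}
We use induction on $V$. In an effective gluing the pieces are connected
through common edges, and every covered edge lies in at least two pieces. Let
each triangle give charge $1/3$ to each of its vertices, and let each pattern
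$G$ share the charge $\phi(G)$ equally among its vertices. If every vertex
receives at least $1$, we are done.

Otherwise some vertex $p$ lies in exactly two pieces, one of which is a
triangle $pij$. The other piece contains $pi$ and $pj$, and no other edge at
$p$. We replace the two pieces by their product. By the Leonov--Shiryaev
formula the cumulant does not change, because a partition which separates them
has a block in which $pi$ is covered once. We then take the mean over $u_{pi}$
and $u_{pj}$, which removes $p$.

If the other piece is a triangle, the result is $u_{ij}^2$. Outside the
excluded case there are further pieces, so we may add $1$ and obtain a pattern
with one edge. The defect does not change. We call this operation a folding.

If the other piece is a pattern $G$, the result is a combination of at most two
patterns, and one of them, say $G'$, gives an effective gluing. The loss of the
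vertex $p$ and of the triangle leaves the defect unchanged, and the remaining
changes are as follows.
\begin{itemize}
\item If $ij\in G'$, then $\phi$ drops by at least $1/2$ and no further vertex
is lost.
\item If $ij\notin G'$, then three edges of $G$ were removed. If $i$ and $j$
both remain in $G'$, then at most one new component appears, so $\phi$ drops by
at least $1$.
\item If only one of $i,j$ remains, then $\phi$ drops by $3/2$ and at most one
further vertex is lost.
\item If neither remains, then $pij$ was a component of $G$. In this case
$\phi$ drops by $2$ and at most two further vertices are lost.
\end{itemize}
The defect never increases, and in the first three cases it strictly decreases.
The new gluing contains a pattern, possibly empty, so the inductive hypothesis
applies to it.
\end{proof}

\begin{corollary}
\label{cor:defect}
A cumulant whose arguments are copies of $T$ and $s\ge1$ variables of the form
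$O_*(h_1),\dots,O_*(h_s)$ is $O(h_1\cdots h_s)$. The cumulants of $T$ of order
at least three are $O(1)$.
\end{corollary}
\begin{proof}
For pattern statistics this follows from Lemma \ref{lem:defect}. For their
products we use the Leonov--Shiryaev formula. Since the partitions connect the
arguments, every block contains a pattern statistic.
\end{proof}

\subsection{Expansion of $\F$}

Only the terms of $\F$ of bounded degree in $u$ enter $\ell$. We may therefore
truncate the series in \eqref{eq:logQ}, and the expansion of $1/a$ around its
value at $u=0$, at a large fixed order. By Cauchy's estimate on the polydisc
$|u_e|\le n^{-1/2}$, where $\|A\|_3\le C\sqrt n$, this changes the relevant
coefficients by less than any prescribed power of $1/n$. The remainder
estimates below hold for each homogeneous component in $u$ separately.

In the rest of this subsection we assume \eqref{eq:typ}, and we return to the
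general case at its end. Since $\sum(\sigma_i^2-1)=0$, Taylor's formula gives
\begin{equation}
\label{eq:eta}
\sum_i\eta_i^{2m}=n+m(m+1)+o(1).
\end{equation}
In particular $(v^T\xi)^2=n/|\eta|^2=1+O(1/n)$. Both $v^Tyv$ and $\xi^Ty\xi$
are equal to $2L_1+o_*(1)$, so \eqref{eq:X} gives
$$a=n+1+\tau_0+o_*(1).$$
By Lemma \ref{lem:walks} we have $B_j=O_*(n^{-1-j/2})$ and
$t_j=O_*(n^{1-j/2})$. The means of $v^Ty^2v$, $v^Ty^4v$ and $\Tr y^2$ are
asymptotic to $-n$, $2n^2$ and $-n^2$, and $\Tr y=0$. Hence, up to $o_*(1)$,
\begin{equation}
\label{eq:values}
t_1=t_2=-1,\qquad nB_0=-1,\qquad n^2B_2=2-1=1.
\end{equation}

We need more precision for $K=\Tr X'^3/(6n)$. Let $A_0=y-D$, $m_j=v^TA_0^jv$
and $\xi'=\Pi\xi$. Then $X'=\Pi A_0\Pi+\tau\xi'\xi'^T$. We have
$|\xi'|^2=O(1/n)$, and $\E A_0^2$ is diagonal with entries $O(n)$. By Lemma
\ref{lem:walks} the term $\tau\xi'\xi'^T$ changes $\Tr X'^3$ only by
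$O_*(\sqrt n(1+|\tau_0|))$. Next,
$$\Tr(\Pi A_0\Pi)^3=6nT-3\Tr y^2D-\Tr D^3-3m_3+3m_1m_2-m_1^3.$$
Here $m_1=2L_1-1+o_*(1)$, and up to $o_*(n)$
\begin{gather*}
\Tr y^2D=-n^2-7n+2nL_2,\qquad\Tr D^3=n,\qquad m_2=-n,\\
m_3=(2nL_3+6T+2n-4nL_1)+3n.
\end{gather*}
The first formula uses \eqref{eq:eta}. The four terms in the parentheses come
from $v^Ty^3v$: they count the paths, the triangles, the walks on one edge and
the walks on two edges. The term $3n$ comes from the products with one factor
$D$. Altogether
\begin{equation}
\label{eq:K}
K=T+\frac n2+\frac43-\frac{3T}n+L_1-L_2-L_3+o_*(1).
\end{equation}

In particular $t_3=6nK/a^3=O_*(1/n)$, so the terms omitted in \eqref{eq:H}
contribute $O_*(n^{-1/2})$ to $\F$. By \eqref{eq:values}, the terms of
\eqref{eq:logQ} other than $NH/3$ sum to $3/4+o_*(1)$. Furthermore, up to
$o_*(1)$,
$$\frac N3t_3(1-3B_0)=K-(1+3\tau_0)\frac Kn,\qquad NB_2=\frac12,\qquad
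\frac N6t_3^2=3\Big(\frac Kn\Big)^2.$$
We conclude that
\begin{equation}
\label{eq:F}
\begin{gathered}
\F=T+\frac n2+\frac{19}{12}+\psi(T/n)+L_1-L_2-L_3+o_*(1),\\
\psi(s)=-3s-(1+3\tau_0)\big(s+\tfrac12\big)-3\big(s+\tfrac12\big)^2.
\end{gathered}
\end{equation}
Also, by \eqref{eq:eta},
\begin{equation}
\label{eq:var}
\frac12\kappa(T,T)=-\frac1{2n^2}\sum_{i<j<l}\eta_i^4\eta_j^4\eta_l^4
=-\frac n{12}-\frac54+o(1).
\end{equation}

For a general point of $\RR$ we still have $\sum\eta_i^{2m}=n+O(1)$ and
$\tau_0=O(\sqrt n)$. The same expansions give $a=n+\tau_0+O_*(1)$,
$K=T+n/2+O_*(1)$ and
\begin{equation}
\label{eq:Fgeneral}
\F=\Big(\frac n{n+\tau_0}\Big)^3\Big(T+\frac n2\Big)+O_*(1),\qquad
\frac12\kappa(T,T)=-\frac n{12}+O(1).
\end{equation}

\subsection{The gluings of defect zero}

\begin{proof}[Proof of Theorem \ref{theo:cumulants}]
The first assertion follows from \eqref{eq:ell}, \eqref{eq:Fgeneral} and
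Corollary \ref{cor:defect}.

For the second one we substitute \eqref{eq:F} into \eqref{eq:ell}. By Corollary
\ref{cor:defect} we may drop the term $o_*(1)$. The cumulants which survive
below have at most four arguments, and these come from components of $\F$ of
degree at most six. So the bound $1400$ on the degree removes none of them.

Consider a cumulant with one argument $T/n$ and the other arguments among $T$,
$T/n$, $L_1$, $L_2$, $L_3$. It is $O(1/n)$, with the exception of
$\kappa(T,T/n)\to-1/6$. By the Leonov--Shiryaev formula, a cumulant with an
argument $(T/n)^j$, $j\geq1$, therefore tends to zero unless its other
arguments are exactly $j$ copies of $T$. In that case it tends to
$j!\,(-1/6)^j$. Thus $\psi(T/n)$ contributes $\psi(-1/6)=-1/6-\tau_0$.

We are left with the cumulants of $T,L_1,L_2,L_3$. Apart from \eqref{eq:var},
only gluings of defect zero matter. None of the patterns has a triangle as a
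component, so the reduction in the proof of Lemma \ref{lem:defect} uses only
foldings. It ends with a gluing in which every vertex has charge exactly one.
Such a vertex lies either in exactly three triangles and no pattern, or in
exactly two patterns and no triangle. By connectedness all vertices are of the
same kind. In the first case, since no edge is covered once, we have three
copies of one triangle or the four faces of a tetrahedron. In the second case
we have two patterns on the same graph.

We now use \eqref{eq:disjoint}. In the limit, the triple triangles and the
tetrahedra contribute
$$\frac1{3!}\binom n3\frac{2^3}{n^3}\to\frac29\qquad\text{and}\qquad
\binom n4\frac{(-1)^6}{n^4}\to\frac1{24}.$$
The pairs of paths contribute $\frac12\E L_3^2\to-1/4$. A pattern with one edge
comes either from $L_1-L_2$ or from a folding. The foldings onto a given edge
have $n-O(1)$ possible vertices $p$, each with the coefficient
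$(1+o(1))/(2!\,n^2)$, so together they act as the statistic $\frac12L_2$. Hence
the pairs of patterns with one edge contribute
$$\frac12\E\Big(L_1-\frac12L_2\Big)^2\to
\frac14\,\E\Big(u_e-\frac{u_e^2+1}2\Big)^2=-1.$$
Adding all the terms, we obtain
\begin{multline*}
\ell=\frac n2+\frac{19}{12}-\Big(\frac16+\tau_0\Big)
-\Big(\frac n{12}+\frac54\Big)+\frac29+\frac1{24}-\frac14-1+o(1)\\
=\frac{5n}{12}-\frac{59}{72}-\tau_0+o(1),
\end{multline*}
as required.
\end{proof}

\end{document}
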